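\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[small,sc]{titlesec}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\M}{\mathcal M}
\newcommand{\DD}{\mathcal D}
\newcommand{\ow}{\overline w}
\newcommand{\uw}{\underline w}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title{\textsc{Free boundary regularity at branching points\\ for two-phase problems with different operators}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study two-phase Bernoulli problems in which the phases obey unrelated elliptic equations and may be separated by a region where the solution vanishes. We prove that flat free boundaries are $C^{1,\gamma}$ graphs, also across the branching points where they detach from each other. The operators can be fully nonlinear and non-convex, and the free boundary conditions can depend on the normal. We then consider minimizers of the two-phase functional with two arbitrary anisotropic energies. Both free boundaries are $C^{1,\gamma}$ outside a closed set of dimension strictly less than $d-2$, and everywhere in the plane. The main ingredient is a $C^{1,\gamma}$ estimate for a thin two-membrane problem which does not reduce to the thin obstacle problem.
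\end{abstract}

\tableofcontents

\section{Introduction}
In a two-phase free boundary problem, two diffusing quantities compete for the same space. There are two basic situations. In the first, the phases fill the domain and are divided by a single interface. In the second, occupying space has a cost and an empty region can open between them. Each phase then has its own boundary, and the two boundaries coincide in some places and separate in others. The first situation has been studied for a large class of equations. The theory of the second has relied on the rotational symmetry of the energy, and our purpose is to remove this restriction.

\subsection{The two-phase Bernoulli problem}
The model case is the functional
\[
\int |\nabla u|^2\,dx+\lambda_1|\{u>0\}|+\lambda_2|\{u<0\}|,\qquad \lambda_1,\lambda_2>0,
\]
which goes back to Alt, Caffarelli and Friedman \cite{ACF}. A point in the boundary of both phases is a \emph{two-phase point}. It is a \emph{branching point} if $\{u=0\}$ has positive measure in each of its neighborhoods. The $C^{1,\gamma}$ regularity at branching points was proved by Spolaor and Velichkov \cite{SV} in the plane, and by De Philippis, Spolaor and Velichkov \cite{DSV} in every dimension. The proof in \cite{DSV} shows by monotonicity formulas that two-phase points are flat, and then improves the flatness by the method of De Silva \cite{DS}. The linearized problem is a thin two-membrane problem for the Laplacian, which splits into a Neumann problem and a thin obstacle problem.

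The improvement of flatness was extended to the $p$-Laplacian by Bayrami and Fotouhi \cite{BF}, and Bayrami \cite{Ba} recently proved that all two-phase points are regular in that case. Chen, He and Wang \cite{CHW} treated flat branching points for energies $F(|\nabla u|^2)$; see also \cite{CI} for a model coupling a compressible and an incompressible fluid. For rotation invariant energies, both linearized operators become the Laplacian after a dilation of the normal variable, so the splitting is still available.

\subsection{From the Laplacian to two unrelated operators}
For a single interface, fully nonlinear equations were studied in \cite{DFS}, and different diffusion laws on the two sides in \cite{AT,CDS,AT2}, among others. With two anisotropic operators, the Alt--Caffarelli--Friedman formula loses its natural scaling \cite{ST}. Even for one phase, anisotropic energies have in general no Weiss formula. This was shown by De Rosa, Neumayer and Yu \cite{DNY}, who nevertheless proved that the singular set of one-phase minimizers has dimension less than $d-2$.

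A related line of work concerns one phase touching a fixed obstacle. Chang-Lara and Savin \cite{CLS} linearized this problem to the thin obstacle problem. Bevilacqua and Carducci \cite{BC} showed that a free boundary condition depending on the normal leads instead to an oblique thin obstacle problem. They solved the latter through tangential semiconvexity, which is also the basis of the theory for convex fully nonlinear operators \cite{MS,FR}. Oblique transmission problems with no thin constraint are treated in \cite{Er}.

To our knowledge, no regularity result at branching points is available for two different anisotropic operators or for fully nonlinear ones. This includes the case of two linear operators with constant, non-proportional coefficients.

\subsection{Main results}
Let $D\subset\R^d$ be open, $d\ge2$. For $u\in C(D)$ we set
\[
u_1:=u^+,\qquad u_2:=u^-,\qquad \Omega_i:=\{u_i>0\},\qquad \Gamma:=\pa\Omega_1\cup\pa\Omega_2,\qquad \sigma_1:=1,\quad\sigma_2:=-1,
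\]
with boundaries taken in $D$. We always have $\{i,j\}=\{1,2\}$. Fix $\Lambda\ge4$ and a modulus of continuity $\omega$. Let $\mathcal R:=\{\Lambda^{-1}<|p|<\Lambda\}$, and let $\M^\pm$ be the Pucci operators with constants $\Lambda^{-1},\Lambda$. For $p,q\in\mathcal R$ and symmetric matrices $M,N$, we assume that:
\begin{itemize}
\item[(F)] $F_i(0,p)=0$, $\ \M^-(M-N)\le F_i(M,p)-F_i(N,p)\le\M^+(M-N)$, and
\[|F_i(M,p)-F_i(M,q)|\le\omega(|p-q|)\|M\|;\]
\item[(H)] $H_i\in C^1(\mathcal R)$, $\ |\nabla H_i|\le\Lambda$, $\ \nabla H_i(p)\cdot p\ge\Lambda^{-1}$, and $|\nabla H_i(p)-\nabla H_i(q)|\le\omega(|p-q|)$.
\end{itemize}
We assume no convexity and no relation between the two phases. For a constant $\kappa\ge0$, the problem is
\begin{equation}\label{e:main}
\left\{\begin{aligned}
&|F_i(D^2u_i,\nabla u_i)|\le\kappa&&\text{in }\Omega_i,\\
&H_i(\nabla u_i)=0&&\text{on }\pa\Omega_i\setminus\pa\Omega_j,\\
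&H_1(\nabla u_1)=H_2(\nabla u_2)\ge0&&\text{on }\pa\Omega_1\cap\pa\Omega_2 .
\end{aligned}\right.
\end{equation}

\subsubsection{Variational motivations}
Two anisotropic conductors, each with a cost per unit volume, lead to the functional
\begin{equation}\label{e:J}
J(u,A):=\sum_{i=1}^2\int_{A\cap\Omega_i}\big(\Phi_i(\nabla u_i)+\lambda_i\big)\,dx .
\end{equation}
Here we assume that:
\begin{itemize}
\item[($\Phi$)] $\Phi_i$ is positively $2$-homogeneous, of class $C^2$ in $\R^d\setminus\{0\}$, and $D^2\Phi_i$ is positive definite there.
\end{itemize}
The simplest example is $\Phi_i(p)=A_ip\cdot p$, with $A_1,A_2$ any two positive definite matrices. We call $u\in H^1_{\rm loc}(D)$ a \emph{minimizer} if $J(u,A)\le J(v,A)$ whenever $A\Subset D$ is open and $v-u\in H^1_0(A)$. We will see that minimizers solve \eqref{e:main} with
\begin{equation}\label{e:FH}
\kappa=0,\qquad F_i(M,p)=\operatorname{tr}\big(D^2\Phi_i(p)M\big),\qquad H_i=\Phi_i-\lambda_i .
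\end{equation}

\subsubsection{Statement of the main results}
Let $\nu$ be a unit vector and $\alpha_1,\alpha_2>0$. We say that $u$ is \emph{$\e$-flat} with direction $\nu$ and slopes $\alpha_i$ if
\begin{equation}\label{e:flat}
\alpha_i(\sigma_i\,x\cdot\nu-\e)^+\le u_i(x)\le\alpha_i(\sigma_i\,x\cdot\nu+\e)^+\qquad\text{in }B_1
\end{equation}
holds in one of the following two ways:
\begin{itemize}
\item \emph{two-phase type}: for $i=1,2$, with $H_1(\alpha_1\nu)=H_2(-\alpha_2\nu)\ge0$;
\item \emph{one-phase type}: for one index $i$, with $H_i(\sigma_i\alpha_i\nu)=0$ and $u_j\equiv0$.
\end{itemize}
Our first result holds with no information on the set where the two free boundaries touch.

\begin{theorem}[Flatness implies regularity]\label{t:flat}
There are $\gamma=\gamma(d,\Lambda)\in(0,1/2]$, and $\overline\e,C>0$ depending on $d,\Lambda,\omega$, with the following property. Let $u$ be a viscosity solution of \eqref{e:main} in $B_1$. Suppose that $u$ is $\e$-flat with direction $e_d$ and slopes in $[4/\Lambda,\Lambda/4]$, where $\e\le\overline\e$ and $\kappa\le\e^2$. Then, for each nonempty phase $\Omega_i$:
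\begin{itemize}
\item in $\{|x'|<1/4,\ |x_d|<1/4\}$, the set $\Omega_i$ is the region on one side of a $C^{1,\gamma}$ graph;
\item at every $x_0\in\pa\Omega_i\cap B_{1/2}$ there is a vector $q_i(x_0)$, with $|q_i(x_0)-\sigma_i\alpha_ie_d|\le C\e$, such that for $|x|<1/2$
\begin{equation}\label{e:exp}
\big(q_i(x_0)\cdot x-C\e|x|^{1+\gamma}\big)^+\le u_i(x_0+x)\le\big(q_i(x_0)\cdot x+C\e|x|^{1+\gamma}\big)^+ .
\end{equation}
\end{itemize}
The free boundary conditions in \eqref{e:main} hold at these points with $q_i$ in place of $\nabla u_i$.
\end{theorem}

We next turn to minimizers, with no flatness assumption. A point of $\Gamma$ is \emph{regular} if it has a neighborhood in which $u$ is Lipschitz and each $\Omega_i$ is either empty or the region on one side of a $C^{1,\gamma}$ graph. The other points of $\Gamma$ form the relatively closed set $\Sing(u)$.

\begin{theorem}[Regularity of minimizers]\label{t:min}
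Assume $(\Phi)$ and $\lambda_1,\lambda_2>0$. There are $\gamma,\tau>0$, depending only on $d,\Phi_i,\lambda_i$, such that the following holds for every minimizer $u$ of \eqref{e:J} in $D$.
\begin{itemize}
\item If $d=2$, then $\Sing(u)=\emptyset$. Thus $u$ is locally Lipschitz, and $\pa\Omega_1$ and $\pa\Omega_2$ are $C^{1,\gamma}$ curves.
\item If $d\ge3$, every compact subset of $\Sing(u)$ has upper Minkowski dimension at most $d-2-\tau$. In particular, $\dim_{\mathcal H}\Sing(u)\le d-2-\tau$.
\end{itemize}
\end{theorem}

The theorem applies to one-phase, two-phase and branching points alike. For $u\ge0$ it recovers the bound of \cite{DNY} for homogeneous integrands; that paper also covers non-homogeneous ones and announces a singular minimizer in $\R^3$. We do not determine the optimal $\gamma$. For $d\ge3$, we do not decide whether a two-phase point can be singular.

Both results rest on the following thin two-membrane problem. It is set in $Q_1$, where $Q_r:=\{(z,y)\in\R^{d-1}\times\R:|z|\le r,\ 0\le y\le r\}$, and it depends on a parameter $\ell\in[0,+\infty]$:
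\begin{equation}\label{e:lin}
\left\{\begin{aligned}
&G_i(D^2w_i)=0&&\text{in }\{y>0\},\\
&w_1+w_2\le0,\quad \pa_yw_1=\pa_yw_2\ge-\ell&&\text{on }\{y=0\},\\
&\pa_yw_i=-\ell&&\text{on }\{y=0\}\cap\{w_1+w_2<0\}.
\end{aligned}\right.
\end{equation}
The operators $G_i$ are uniformly elliptic and $G_i(0)=0$. Solutions are understood in the relaxed sense of Definition \ref{d:rel}, which does not require continuity at $\{y=0\}$.

\begin{theorem}[Regularity for the thin two-membrane problem]\label{t:lin}
There are $\gamma_0\in(0,1)$ and $C>0$, depending only on $d$ and the ellipticity constants, such that every relaxed solution of \eqref{e:lin} with $|w_i|\le1$ satisfies:
\begin{itemize}
\item[(i)] $w_1$ and $w_2$ are continuous up to $\{y=0,\ |z|<1\}$;
\item[(ii)] if $\ell=+\infty$, then $w_1+w_2=0$ on $\{y=0,\ |z|<1\}$;
\item[(iii)] if $w_1(0)+w_2(0)=0$, there are $a\in\R^{d-1}$ and $p\ge-\ell$, with $|a|+|p|\le C$, such that
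\[
|w_i(z,y)-w_i(0)-\sigma_i\,a\cdot z-py|\le C(|z|+y)^{1+\gamma_0}\qquad\text{in }Q_{1/2},\quad i=1,2 .
\]
\end{itemize}
\end{theorem}

\subsection{Difficulties and strategy of the proof}
\noindent{\it Flat free boundaries: compactness without a partial Harnack inequality.}
We follow the linearization scheme of \cite{DS,DSV}. As in \cite{BC}, the dependence of $H_i$ on the direction produces oblique derivatives. The two phases have different oblique directions, but they interact only on a hyperplane, so each direction can be straightened by its own shear. In place of a partial Harnack inequality we use the half-relaxed limits of Barles and Perthame \cite{BP}. Their continuity is then a consequence of the theory of \eqref{e:lin}.

\medskip
\noindent{\it The singular set: absence of monotonicity formulas.}
We have neither homogeneous blow-ups nor an a priori Lipschitz bound. The proof of Theorem \ref{t:min} has two parts.
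\begin{itemize}
\item[(i)] By Theorem \ref{t:flat}, near a singular point some derivative $\pa_eu$ changes sign inside a phase, at every scale where the energy is doubling.
\item[(ii)] Each sign change lets us lower the energy of the maximum of $u$ and a small translate of $u$. Minimality bounds the total gain over all points and scales, and this bound improves itself to a power decay.
\end{itemize}
The comparison with translates comes from Savin and Valdinoci \cite{SaV} and Cinti, Serra and Valdinoci \cite{CSV}. Bounds of this type for singular sets originate in \cite{SSA}.

\medskip
\noindent{\it The linearized problem: absence of semiconvexity.}
When $G_1\neq G_2$, the sum $w_1+w_2$ satisfies no elliptic equation, and tangential semiconvexity is not available. We use first order comparison only.
\begin{itemize}
\item[(i)] In Lemma \ref{l:half} we prove an oscillation estimate for the difference of two solutions, taken on both membranes at once. It yields continuity and a tangential Lipschitz bound.
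\item[(ii)] This estimate improves a bound on a tangential derivative as soon as the bound is not sharp in the interior of \emph{either} membrane. At a contact point, the constraint $w_1+w_2\le0$ forces this to happen for the upper bound or for the lower bound (Lemma \ref{l:osc}). The alternative is in the spirit of Uraltseva's argument for the Signorini problem \cite{Ur}, but it does not involve the measure of the contact set.
\end{itemize}

\section{Minimizers are viscosity solutions}
In this section we define viscosity solutions and prove the properties of minimizers that we need.

\begin{definition}[Viscosity solutions of \eqref{e:main}]\label{d:visc}
A function $u\in C(D)$ is a viscosity solution if the following holds for every $\varphi$ of class $C^2$ near a point $x_0$, with $p:=\nabla\varphi(x_0)$.
\begin{itemize}
\item[(E)] Let $x_0\in\Omega_i$. If $\varphi$ touches $u_i$ from below at $x_0$, then $\M^-(D^2\varphi(x_0))\le\kappa$, and also $F_i(D^2\varphi(x_0),p)\le\kappa$ when $p\in\mathcal R$. If it touches from above, then $\M^+(D^2\varphi(x_0))\ge-\kappa$, and also $F_i(D^2\varphi(x_0),p)\ge-\kappa$ when $p\in\mathcal R$.
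\end{itemize}
Moreover, if $x_0\in\pa\Omega_i$, $\varphi(x_0)=0$ and $p\in\mathcal R$, then:
\begin{itemize}
\item[(a)] if $u_i\le\varphi^+$ near $x_0$, then $H_i(p)\ge0$;
\item[(b)] if $x_0\notin\pa\Omega_j$ and $\varphi\le u_i$ near $x_0$, then $H_i(p)\le0$;
\item[(c)] if $x_0\in\pa\Omega_j$, and $\varphi\le u_i$, $u_j\le\beta\varphi^-$ near $x_0$ for some $\beta>0$ with $-\beta p\in\mathcal R$, then $H_i(p)\le H_j(-\beta p)$.
\end{itemize}
\end{definition}

The class of problems satisfying (F) and (H) is invariant under rotations. It is also invariant under the rescaling $u_{x_0,r}(x):=u(x_0+rx)/r$, which replaces $\kappa$ by $r\kappa$.

\begin{proposition}\label{p:visc}
Assume $(\Phi)$ and $\lambda_i\ge0$. Every minimizer of $J$ is a viscosity solution of \eqref{e:main} with the data \eqref{e:FH}, for every sufficiently large $\Lambda$.
\end{proposition}

\subsection{Continuity, non-degeneracy and compactness}
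We recall three standard facts; see \cite[Chapters 7 and 8]{Gi}.
\begin{itemize}
\item[(S1)] The integrand of $J$ lies between $c|\nabla u|^2$ and $C(1+|\nabla u|^2)$. Hence a minimizer in $B_4$ is H\"older continuous in each $B_s$, $s<4$, with seminorm at most $C_s(1+\|\nabla u\|_{L^2(B_4)})$. The estimate is uniform for bounded $\lambda_i$.
\item[(S2)] In $\Omega_i$ the function $u_i$ is \emph{$\Phi_i$-harmonic}, that is, $\diver\nabla\Phi_i(\nabla u_i)=0$. Such functions satisfy interior $C^{1,\alpha}$ estimates. The difference of two of them solves a linear uniformly elliptic equation in divergence form, so the comparison principle and the Harnack inequality apply to it.
\item[(S3)] Testing this equation with $\eta^2(u_i-k)^+$, $k>0$, gives the Caccioppoli inequalities for $u_i$. Therefore, for concentric balls $B_r\subset B_{2r}\Subset D$,
\[
\sup_{B_r}u_i^2+r^{2-d}\int_{B_r}|\nabla u_i|^2\le Cr^{-d}\int_{B_{2r}}u_i^2 .
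\]
\end{itemize}

\begin{lemma}[Non-degeneracy]\label{l:nd}
If $u$ is a minimizer, $x_0\in\overline\Omega_i$ and $B_r(x_0)\Subset D$, then $\sup_{B_r(x_0)}u_i\ge c\sqrt{\lambda_i}\,r$, where $c=c(d,\Phi_i)>0$.
\end{lemma}
\begin{proof}
By approximation we may assume that $x_0=0\in\Omega_i$, and we may take $\lambda_i>0$. Set $m(r):=(\sqrt{\lambda_i}\,r)^{-1}\sup_{B_r}u_i$. In $B_r$, replace $u_i$ by $\min\{u_i,\,2\sqrt{\lambda_i}\,m(r)(|x|-r/2)^+\}$. Minimality gives $|\Omega_i\cap B_{r/2}|\le Cm(r)^2r^d$, and then (S3) gives $m(r/4)\le Cm(r)^2$. If $m(r)\le1/(2C)$, it follows that $m(4^{-n}r)\to0$. This contradicts $u_i(0)>0$.
\end{proof}

\begin{lemma}[Compactness]\label{l:comp}
Let $u^k$ be minimizers in $B_4$ with weights $\lambda_i^k\to\lambda_i^\infty\in[0,\infty)$. Assume that $u^k(0)=0$ and $\int_{B_4}|\nabla u^k|^2\le1$. Then a subsequence converges locally uniformly to a minimizer $U$ with weights $\lambda_i^\infty$.
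\end{lemma}
\begin{proof}
Denote the functionals by $J^k$ and $J^\infty$. By (S1), a subsequence converges locally uniformly and weakly in $H^1$, and we may assume that $|\nabla u^k|^2dx\rightharpoonup\mu$. Let $V=U$ outside $B_s$, where $s<4$ and $\mu(\pa B_s)=0$. For $s<t<4$ take a cutoff $\eta$ supported in $B_t$, with $\eta=1$ in $B_s$. Comparing $u^k$ with $\eta V+(1-\eta)u^k$ gives
\[
J^k(u^k,B_s)\le J^k(V,B_s)+C\int_{B_t\setminus B_s}\big(1+|\nabla U|^2+|\nabla u^k|^2+|\nabla\eta|^2|u^k-U|^2\big).
\]
Let $k\to\infty$ and then $t\to s$. On the left we use the convexity of $\Phi_i$ and Fatou's lemma. We obtain $J^\infty(U,B_s)\le J^\infty(V,B_s)$.
\end{proof}

\subsection{The free boundary conditions}
\begin{proof}[Proof of Proposition \ref{p:visc}]
Suppose that (E) fails for a function $\varphi$ touching from below. For small $\eta>0$, the function $\varphi-\eta|x-x_0|^2$ is then a weak subsolution near $x_0$ which touches $u_i$ strictly. This contradicts the comparison principle. Touching from above is symmetric. We prove (a), (b) and (c) in three steps.

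\smallskip\noindent{\it Step 1. Barriers.}
Let $\varphi(x_0)=0$, $p\ne0$ and $\beta>0$. Define
\[
\chi:=\varphi-|x-x_0|^2+\delta^2/2,\qquad \psi_i:=(1-\eta)\chi+N\chi^2,\qquad\psi_j:=-(\beta+\eta)\chi-N\chi^2 .
\]
We choose first $\eta$ small, then $N$ large, then $\delta$ small. In $B:=B_\delta(x_0)$ we then have $N|\chi|\le\eta$ and
\[
\diver\nabla\Phi_i(\nabla\psi_i)>0>\diver\nabla\Phi_j(\nabla\psi_j),
\]
and $\nabla\psi_i$, $\nabla\psi_j$ are as close as we wish to $p$, $-\beta p$. The functions $\psi_i$ and $-\psi_j$ have the sign of $\chi$, which is positive at $x_0$. Near $\pa B$ we have $\chi\le\varphi$, so that $\psi_i^+\le\varphi^+$ and $\psi_j^+\ge\beta\varphi^-$ there. Write $J_i$ for the $i$-th term of $J(\cdot,B)$.

\smallskip\noindent{\it Step 2. Two energy inequalities.}
Suppose that $\varphi\le u_i$ in $B$ and $u_i(x_0)=0$. Set $g:=(\psi_i-u_i)^+\in H^1_0(B)$ and $Z_i:=\{u_i=0<\psi_i\}\cap B$. On $\{g>0\}\cap\Omega_i$, convexity gives
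\[
\Phi_i(\nabla\psi_i)-\Phi_i(\nabla u_i)\le\nabla\Phi_i(\nabla\psi_i)\cdot\nabla g .
\]
On $Z_i$, Euler's identity gives $\Phi_i(\nabla\psi_i)+\lambda_i=\nabla\Phi_i(\nabla\psi_i)\cdot\nabla g-H_i(\nabla\psi_i)$. Since $g\not\equiv0$, an integration by parts yields
\begin{equation}\label{e:cal1}
J_i(\max\{u_i,\psi_i\})-J_i(u_i)<-\int_{Z_i}H_i(\nabla\psi_i).
\end{equation}
Suppose now that $u_j\le\beta\varphi^-$ in $B$ and $x_0\in\pa\Omega_j$. Set $g':=(u_j-\psi_j^+)^+\in H^1_0(B)$ and $Z_j:=\{\psi_j\le0<u_j\}\cap B$. On $\{g'>0,\ \psi_j>0\}$ we have $\Phi_j(\nabla\psi_j)-\Phi_j(\nabla u_j)\le-\nabla\Phi_j(\nabla\psi_j)\cdot\nabla g'$. On $Z_j$, convexity and Euler's identity give
\[
-\Phi_j(\nabla u_j)-\lambda_j\le-\nabla\Phi_j(\nabla\psi_j)\cdot\nabla g'+H_j(\nabla\psi_j).
\]
Since $g'\not\equiv0$, we obtain
\begin{equation}\label{e:cal2}
J_j(\min\{u_j,\psi_j^+\})-J_j(u_j)<\int_{Z_j}H_j(\nabla\psi_j).
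\end{equation}

\noindent{\it Step 3. Conclusion.}
If (a) fails for the phase $j$, we apply \eqref{e:cal2} with $\beta=1$ and with $\varphi$ the opposite of the test function. This contradicts minimality. If (b) fails, then $u_j\equiv0$ near $x_0$, and \eqref{e:cal1} contradicts minimality.

If (c) fails, then (a) gives $H_i(p)>H_j(-\beta p)\ge0$. We may therefore assume that $H_i(\nabla\psi_i)>\max\{H_j(\nabla\psi_j),0\}$ in $B$. The functions $\max\{u_i,\psi_i\}$ and $\min\{u_j,\psi_j^+\}$ are never positive at the same point, so together they define a competitor. Moreover, $Z_j\subset Z_i$ up to the null set $\{\chi=0\}$. The sum of \eqref{e:cal1} and \eqref{e:cal2} contradicts minimality.
\end{proof}

\section{Regularity of flat free boundaries}
In this section we prove Theorem \ref{t:flat}. We use Theorem \ref{t:lin}, whose proof in Section \ref{s:lin} is independent of the rest of the paper. The argument has three parts:
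\begin{itemize}
\item in Section \ref{ss:lin} we show that flat solutions linearize to \eqref{e:lin};
\item in Section \ref{ss:iof} we prove an improvement of flatness lemma;
\item in Section \ref{ss:it} we iterate it at every free boundary point.
\end{itemize}

\subsection{The linearized problem}\label{ss:lin}
\begin{definition}[Relaxed solutions of \eqref{e:lin}]\label{d:rel}
A relaxed solution $w$ consists of bounded functions $\uw_i\le\ow_i$ on $Q_1$, $i=1,2$, which are lower and upper semicontinuous respectively. In $\{y>0\}$ they coincide with a viscosity solution $w_i$ of $G_i(D^2w_i)=0$. At every $x_0\in\{y=0,\ |z|<1\}$, for both choices of $i$ and all polynomials $\phi_i,\phi_j$, we require:
\begin{itemize}
\item[(L0)] $\ow_i(x_0)+\uw_j(x_0)\le0$;
\item[(L1)] if $\phi_i$ touches $\ow_i$ from above at $x_0$, then $\pa_y\phi_i(x_0)\ge-\ell$;
\item[(L2)] if $\phi_i$ touches $\uw_i$ from below at $x_0$, $\ \ow_j\le\phi_j$ near $x_0$, and $\phi_i+\phi_j\equiv0$ on $\{y=0\}$, then
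\[\pa_y\phi_i(x_0)\le\max\{\pa_y\phi_j(x_0),-\ell\}.\]
\end{itemize}
\end{definition}

Let $u^k$ be solutions of \eqref{e:main} in $B_1$, with data $F_i^k,H_i^k$ and $\kappa_k\le\e_k^2$, where $\e_k\to0$. Suppose that $u^k$ is $\e_k$-flat with direction $e_d$ and slopes $\alpha_i^k\in[2/\Lambda,\Lambda/2]$. We assume that all $u^k$ are of the same type. In the one-phase type we take $u_2^k\equiv0$ and make the following definitions only for $i=1$. Set $y_i:=\sigma_ix_d$ and
\[
w_i^k:=\frac1{\e_k}\Big(\frac{u_i^k}{\alpha_i^k}-y_i\Big),\qquad h_k:=H_i^k(\sigma_i\alpha_i^ke_d)\ge0,\qquad W_i^k:=\alpha_i^k\nabla H_i^k(\sigma_i\alpha_i^ke_d).
\]
Along a subsequence, $h_k/\e_k\to\ell\in[0,+\infty]$ and $W_i^k\to W_i$. By (H), we have $|W_i|\le\Lambda^2$ and $\sigma_iW_i\cdot e_d\ge\Lambda^{-1}$. Moreover, for every convergent sequence $\xi_k\to\xi$,
\begin{equation}\label{e:taylor}
H_i^k\big(\alpha_i^k(\sigma_ie_d+\e_k\xi_k)\big)=h_k+\e_kW_i\cdot\xi+o(\e_k).
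\end{equation}
For $x\in B_1\cap\{y_i\ge0\}$ define
\[
\ow_i(x):=\limsup_{k\to\infty,\ \overline{\Omega_i^k}\,\ni\,\tilde x\to x}w_i^k(\tilde x),\qquad\uw_i(x):=\liminf_{k\to\infty,\ \tilde x\to x}w_i^k(\tilde x).
\]
By \eqref{e:flat}, $-1\le\uw_i\le\ow_i\le1$. Note also that $w_i^k=-y_i/\e_k$ outside $\Omega_i^k$, so $w_i^k\to+\infty$ locally uniformly in $\{y_i<0\}$.

Choose $r_0=r_0(\Lambda)$ such that the shears $T_i(z,y):=r_0\big((z,0)+yW_i\big)$ map $Q_1$ into $B_{1/2}$. The maps $T_1$ and $T_2$ agree on $\{y=0\}$, and $\pa_y(r_0^{-1}f\circ T_i)=(W_i\cdot\nabla f)\circ T_i$.

\begin{lemma}[Linearization]\label{l:linz}
Along a subsequence, the functions $r_0^{-1}\ow_i\circ T_i$ and $r_0^{-1}\uw_i\circ T_i$ form a relaxed solution of \eqref{e:lin}, with ellipticity constants depending only on $d,\Lambda$. In the one-phase type, this holds with $\ell=0$ if, in the variables $(z,y)$, we define $\ow_2:=-\uw_1$ and $\uw_2:=-\ow_1$.
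\end{lemma}
\begin{proof}
We work in the variables $x$, where $\pa_y$ corresponds to $W_i\cdot\nabla$. Steps 2--4 concern the two-phase type.

\smallskip\noindent{\it Step 1. The interior equation.}
In $\Omega_i^k$ we have, in the viscosity sense,
\begin{equation}\label{e:pucci}
\M^-(D^2w_i^k)\le\Lambda\e_k,\qquad\M^+(D^2w_i^k)\ge-\Lambda\e_k .
\end{equation}
By the Krylov--Safonov estimate \cite[Chapter 4]{CC}, a subsequence of $w_i^k$ converges locally uniformly in $B_1\cap\{y_i>0\}$. The operators $M\mapsto(\alpha_i^k\e_k)^{-1}F_i^k(\alpha_i^k\e_kM,\sigma_i\alpha_i^ke_d)$ also converge locally uniformly along a subsequence. By (F) and (E), the limit function solves the limit equation. The shears preserve uniform ellipticity. From now on the subsequence is fixed, and $x_0\in B_1\cap\{x_d=0\}$.

\smallskip\noindent{\it Step 2. Proof of (L0).}
For small $\delta>0$, consider the cylinder $\{|x'-x_0'|\le\delta,\ |x_d|\le\delta\}$ and the function
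\[
\phi:=3\delta^{-2}\big(|x'-x_0'|^2+Ny_i(2\delta-y_i)\big),
\]
where $N\ge1$ is such that $\M^+(D^2\phi)<0$. Since $y_i\ge-\e_k$ on $\overline{\Omega_i^k}$, on this set we have $\phi\ge-o(1)$ in the cylinder and $\phi\ge3-o(1)$ on its boundary. Along a subsequence, the maximum of $w_i^k-\phi$ over the part of $\overline{\Omega_i^k}$ in the cylinder is at least $\ow_i(x_0)-o(1)$. Since $|w_i^k|\le1$ there, it is not attained on the boundary of the cylinder. By \eqref{e:pucci}, it is not attained in $\Omega_i^k$. So it is attained at some $x_k\in\pa\Omega_i^k$, where $u^k(x_k)=0$ and
\[
w_j^k(x_k)=-w_i^k(x_k)\le-\ow_i(x_0)+o(1).
\]
Thus $\uw_j\le-\ow_i(x_0)$ at some point of $\{x_d=0\}$ within distance $\delta$ of $x_0$. We let $\delta\to0$ and use lower semicontinuity.

\smallskip\noindent{\it Step 3. Proof of (L1).}
Add $|x-x_0|^2+\eta y_i-Ny_i^2$ to $\phi_i$, with $\eta$ small and $N$ large. This changes $\nabla\phi_i(x_0)$ by at most $\eta$. We may thus assume that the touching is strict and that $\M^+(D^2\phi_i)<0$ in a small closed ball $\overline B$ around $x_0$. Along a subsequence, $w_i^k-\phi_i$ attains its maximum $t_k$ over $\overline B\cap\overline{\Omega_i^k}$ at points $x_k\to x_0$. By \eqref{e:pucci}, $x_k\in\pa\Omega_i^k$. We apply (a) to $\varphi:=\alpha_i^k(y_i+\e_k(\phi_i+t_k))$. By \eqref{e:taylor}, we get $W_i\cdot\nabla\phi_i(x_0)\ge-\ell$.

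\smallskip\noindent{\it Step 4. Proof of (L2).}
Subtract $|x-x_0|^2+\eta y_i-Ny_i^2$ from $\phi_i$, and add $|x-x_0|^2+\eta y_j-Ny_j^2$ to $\phi_j$. The sum $\phi_i+\phi_j$ still vanishes on $\{x_d=0\}$. We may now assume that, in a small ball $\overline B$, the inequalities $\phi_i\le\uw_i$ and $\ow_j\le\phi_j$ are strict away from $x_0$, and that $\M^-(D^2\phi_i)>0>\M^+(D^2\phi_j)$. Let $g$ be the polynomial $(\phi_i+\phi_j)/y_j$, and set
\[
\varphi_t:=\alpha_i^k\big(y_i+\e_k(\phi_i+t)\big),\qquad
\psi_t:=-\frac{\alpha_j^k}{\alpha_i^k}(1+\e_kg)\varphi_t=\alpha_j^k\Big(y_j+\e_k\big(\phi_j-t-\e_kg(\phi_i+t)\big)\Big).
\]
The largest $t$ for which $\varphi_t\le u_i^k$ and $u_j^k\le\psi_t^+$ in $\overline B$ is
\[
t_k=\min\Big\{\min_{\overline B}(w_i^k-\phi_i),\ \min_{\overline B\cap\overline{\Omega_j^k}}\frac{\phi_j-\e_kg\phi_i-w_j^k}{1+\e_kg}\Big\}.
\]
Along a subsequence $t_k\to0$, and by strictness it is attained at points $x_k\to x_0$.

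Suppose that $t_k$ is the first minimum. Then $x_k\notin\Omega_i^k$ by \eqref{e:pucci}. Also $x_k\in\overline{\Omega_i^k}$, because outside this set $w_i^k-\phi_i=-y_i/\e_k-\phi_i$ has no critical points. So $x_k\in\pa\Omega_i^k$ and $\varphi_{t_k}(x_k)=0$.

Suppose instead that $t_k$ is the second minimum. Then $x_k\in\pa\Omega_j^k$ by \eqref{e:pucci}, so $\psi_{t_k}(x_k)=0=\varphi_{t_k}(x_k)$. Since $\varphi_{t_k}\le u_i^k$ and $\nabla\varphi_{t_k}\neq0$, again $x_k\in\pa\Omega_i^k$.

In both cases we can apply either (b) or (c) at $x_k$. In (c) we may take any $\beta$ slightly larger than $(\alpha_j^k/\alpha_i^k)(1+\e_kg(x_k))$. Letting $\beta$ decrease to this value, we find
\[
H_i^k(\nabla\varphi_{t_k}(x_k))\le\max\{H_j^k(\nabla\psi_{t_k}(x_k)),0\}.
\]
By \eqref{e:taylor}, this gives $W_i\cdot\nabla\phi_i(x_0)\le\max\{W_j\cdot\nabla\phi_j(x_0),-\ell\}$.

\smallskip\noindent{\it Step 5. The one-phase type.}
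Here $h_k=0$. Step 3 gives $\pa_y\phi\ge0$ for polynomials touching $\ow_1$ from above. Step 4, with the first minimum only and with (b), gives $\pa_y\phi\le0$ for polynomials touching $\uw_1$ from below. The reflected functions have the same two properties, with the operator $G_2(M):=-G_1(-M)$. Hence (L1) and (L2) hold with $\ell=0$, and (L0) holds with equality.
\end{proof}

\subsection{Improvement of flatness}\label{ss:iof}
Let $\gamma_0$ be the exponent in Theorem \ref{t:lin} for the ellipticity constants of Lemma \ref{l:linz}, and set $\gamma:=\gamma_0/2$.

\begin{lemma}[Improvement of flatness]\label{l:iof}
There are $\e_0,\rho_0>0$ and $C\ge1$, depending on $d,\Lambda,\omega$, with the following property. Let $u$ be a solution in $B_1$ with $0\in\pa\Omega_1$. Suppose that $u$ is $\e$-flat with slopes in $[2/\Lambda,\Lambda/2]$, where $\e\le\e_0$ and $\kappa\le\e^2$. Then, for some $\rho\in[\rho_0,1/2]$, one of the following holds.
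\begin{itemize}
\item[(A)] The function $u_{0,\rho}$ is $\rho^\gamma\e$-flat, of the same type as $u$.
\item[(B)] The flatness of $u$ is of two-phase type, $B_\rho$ contains no two-phase point, and $(u^+)_{0,\rho}$ is a $C\e$-flat solution of one-phase type.
\end{itemize}
In both cases the direction and the slopes change by at most $C\e$.
\end{lemma}
\begin{proof}
Suppose that the statement fails for $\e_0=\rho_0=1/k$ and $C=k$, for every $k$. After rotations, we obtain a sequence $u^k$ as in Section \ref{ss:lin}. By Lemma \ref{l:linz} and Theorem \ref{t:lin}(i), the functions $w_i:=\ow_i=\uw_i$ are continuous near the origin. Since $w_1^k(0)=0$, we have $w_1(0)=0$, and hence $w_2(0)\le0$.

\smallskip\noindent{\it Case 1. $w_2(0)=0$.}
This includes the one-phase type, for which we ignore $i=2$ below. By Theorem \ref{t:lin}(iii), there are vectors $\xi_i=(\sigma_ia,\xi_{i,d})$ such that
\[
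|w_i(x)-\xi_i\cdot x|\le C|x|^{1+\gamma_0}\quad\text{near }0,\qquad W_1\cdot\xi_1=W_2\cdot\xi_2=p\ge-\ell .
\]
In the one-phase type $p=0$, because $w_2=-w_1$ in the variables $(z,y)$. Fix $\rho$ so small that $C\rho^{1+\gamma_0}<\rho^{1+\gamma}/2$. By the definition of $\ow_i$ and $\uw_i$, for large $k$ we have
\[
w_i^k\ge\xi_i\cdot x-\tfrac12\rho^{1+\gamma}\ \text{ in }B_\rho,\qquad w_i^k\le\xi_i\cdot x+\tfrac12\rho^{1+\gamma}\ \text{ in }B_\rho\cap\Omega_i^k .
\]
With $q_i^k:=\alpha_i^k(\sigma_ie_d+\e_k\xi_i)$, this means that
\begin{equation}\label{e:trap}
\big(q_i^k\cdot x-\tfrac12\alpha_i^k\e_k\rho^{1+\gamma}\big)^+\le u_i^k\le\big(q_i^k\cdot x+\tfrac12\alpha_i^k\e_k\rho^{1+\gamma}\big)^+\qquad\text{in }B_\rho .
\end{equation}
Let $\nu_k$ be the unit vector in the direction $(\e_ka,1)$, and let $\beta_i^k:=\alpha_i^k(1+\e_k\sigma_i\xi_{i,d})$. Then $q_i^k=\sigma_i\beta_i^k\nu_k+O(\e_k^2)$. By \eqref{e:taylor} and the inequality $p\ge-\ell$,
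\[
H_i^k(\sigma_i\beta_i^k\nu_k)=h_k+\e_kp+o(\e_k)=(h_k+\e_kp)^++o(\e_k).
\]
By (H), the radial derivative of $H_i^k$ is bounded below. So we can change each $\beta_i^k$ by $o(\e_k)$ to make both values exactly equal to $(h_k+\e_kp)^+$. With these slopes and the direction $\nu_k$, \eqref{e:trap} gives (A) for large $k$. This is a contradiction.

\smallskip\noindent{\it Case 2. $w_2(0)<0$.}
By Theorem \ref{t:lin}(ii), $\ell<+\infty$, so $h_k=O(\e_k)$. Fix $\rho$ such that $w_1+w_2<0$ on $\overline B_\rho\cap\{x_d=0\}$. At a two-phase point of $u^k$ we have $w_1^k+w_2^k=0$. Hence $B_\rho$ contains no such point for large $k$, and $(u^k)^+$ is a solution in $B_\rho$. By (H), we can change $\alpha_1^k$ by $O(\e_k)$ to obtain $H_1^k(\alpha_1^ke_d)=0$. Then \eqref{e:flat} gives (B), with a constant independent of $k$. This is again a contradiction.
\end{proof}

\subsection{Proof of the $\e$-regularity theorem}\label{ss:it}
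\begin{proof}[Proof of Theorem \ref{t:flat}]
By symmetry we consider $i=1$. Let $x_0\in\pa\Omega_1\cap B_{1/2}$. Since $|x_0\cdot e_d|\le\e$, the function $u_{x_0,1/2}$ is $4\e$-flat. We apply Lemma \ref{l:iof} repeatedly. Alternative (B) occurs at most once, and after it we continue with $u^+$.

We obtain radii $r_n$, with $r_{n+1}/r_n\in[\rho_0,1/2]$, at which the flatness is at most $C\e r_n^\gamma$. The changes of direction and slopes are therefore summable. For small $\overline\e$, the slopes stay in $[2/\Lambda,\Lambda/2]$ and the flatness stays below $\e_0$. The condition on $\kappa$ is preserved because $\gamma\le1/2$. The vectors $\alpha_1\nu$ converge, with error $C\e r_n^\gamma$, to a vector $q_1(x_0)$, and \eqref{e:exp} follows.

At a two-phase point (B) never occurs, so the same iteration gives $q_2(x_0)$, and $H_1(q_1)=H_2(q_2)\ge0$. At any other point, flatness of two-phase type cannot hold at all scales, so $H_1(q_1)=0$.

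Finally, let $x_0,x_1\in\pa\Omega_1\cap B_{1/2}$ and $s:=|x_1-x_0|\le1/8$. From \eqref{e:exp} we get
\[
|q_1(x_0)\cdot(x_1-x_0)|\le C\e s^{1+\gamma},\qquad|q_1(x_1)-q_1(x_0)|\le C\e s^\gamma .
\]
The second bound follows by comparing the two expansions in $B_{s/2}(x_0+se_d)$. By \eqref{e:flat}, every vertical segment of the cylinder meets $\pa\Omega_1$, and only in $\{|x_d|\le\e\}$. By the first bound, it does so exactly once. The two bounds then show that the resulting graph is $C^{1,\gamma}$.
\end{proof}

\section{Dimension of the singular set}
In this section we prove Theorem \ref{t:min}. Constants may depend on $d$, $\Phi_i$ and $\lambda_i>0$. We fix a dense sequence $(e^n)$ of unit vectors, and we set
\[
E(A):=\int_A(1+|\nabla u|^2)\,dx .
\]

\subsection{Derivatives change sign near singular points}
\begin{lemma}\label{l:sign}
For every $\vartheta>0$ there is $\delta>0$ with the following property. Let $u$ be a minimizer, $x_0\in\Sing(u)$ and $B_{4r}(x_0)\Subset D$. Assume that
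\[
E(B_r(x_0))\ge\vartheta E(B_{4r}(x_0)),\qquad\text{and set}\qquad a^2:=r^{-d}E(B_{4r}(x_0)).
\]
Then there are an index $i$, a direction $e=e^n$ with $n\le1/\delta$, and a ball $B=B_\rho(z)$ such that:
\begin{itemize}
\item $B_{2\rho}(z)\subset\Omega_i\cap B_{4r}(x_0)$;
\item $B_{\rho/2}(z)$ contains two balls of radius $\delta r$, on which $\pa_eu_i\ge\delta a$ and $\pa_eu_i\le-\delta a$ respectively.
\end{itemize}
\end{lemma}
\begin{proof}
Suppose that the statement fails for $\delta=1/k$, for every $k$. Denote by $u^k$ the corresponding functions $u_{x_0,r}/a$, and by $a_k\ge|B_4|^{1/2}$ the values of $a$. Each $u^k$ is a minimizer in $B_4$ with weights $\lambda_i^k=\lambda_i/a_k^2$, and
\begin{equation}\label{e:norm}
0\in\Sing(u^k),\qquad\int_{B_4}|\nabla u^k|^2\le1,\qquad\int_{B_1}\big(a_k^{-2}+|\nabla u^k|^2\big)\ge\vartheta .
\end{equation}
By Lemma \ref{l:comp}, along a subsequence $u^k\to U$, a minimizer with $U(0)=0$. Its weights $\lambda_i^\infty$ are either both positive or both zero.

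\smallskip\noindent{\it Step 1. $U$ is piecewise affine.}
By (S2), $u^k_i\to U_i$ in $C^1_{\rm loc}(\{U_i>0\})$. Let $\overline{B_{2\rho}(z)}\subset\{U_i>0\}$. No derivative $\pa_{e^n}U_i$ takes both signs in $B_{\rho/2}(z)$, since otherwise $u^k$ would satisfy the conclusion for large $k$. By density, all values of $\nabla U_i$ in this ball lie on one ray. So $U_i=f(x\cdot\nu)$ there, with $f'\ge0$, and the equation reads $(2\Phi_i(\nu)f')'=0$. Thus $U_i$ is locally affine in $\{U_i>0\}$.

It follows that each component of $\{U\ne0\}$ is a \emph{cap} $B_4\cap\{L>0\}$, with $L$ affine and $|U|=L$ on it. Since $U(0)=0$, no cap is the whole ball. The caps are disjoint, and a cap meeting $B_s$, $s<4$, has volume at least $c(s)>0$. Hence they are locally finite in number.

\smallskip\noindent{\it Step 2. The shape of $U$ near the origin.}
Consider a point of $B_4$ on the boundary of a cap, where $U_i=L^+$. There are two possibilities.
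\begin{itemize}
\item The point lies on the boundary of no other cap. By Proposition \ref{p:visc}, conditions (a) and (b) give $\Phi_i(\nabla L)=\lambda_i^\infty$. In particular, $\lambda_i^\infty>0$.
\item The point lies on the boundary of a second cap. The two caps are then complementary in $B_4$. They cannot belong to the same phase: otherwise $U_i>0$ almost everywhere, and its $\Phi_i$-harmonic replacement in a small ball would lower the energy. By (a) and (c), we get $U_i=\alpha_i(\sigma_ix\cdot\nu)^+$ for $i=1,2$, with
\begin{equation}\label{e:tp}
\Phi_1(\alpha_1\nu)-\lambda_1^\infty=\Phi_2(-\alpha_2\nu)-\lambda_2^\infty=:h\ge0 .
\end{equation}
\end{itemize}
If the weights vanish, then $a_k\to\infty$, and \eqref{e:norm} and (S3) show that $U\not\equiv0$. So there is a cap, and the second possibility occurs. If the weights are positive, Lemma \ref{l:nd} applied to $u^k$ shows that $U$ does not vanish identically near $0$. So $0$ lies on the boundary of a cap, and one of the two possibilities occurs at $0$.

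\smallskip\noindent{\it Step 3. The origin is regular for $u^k$.}
Multiplying all functions by a constant, we may assume that one slope of $U$ at the origin equals $1$. By \eqref{e:tp}, the other slope, if present, is bounded above and below in terms of $\Phi_1$, $\Phi_2$ and $\lambda_1/\lambda_2$. We can thus fix $\Lambda$, and hence $\gamma$, in terms of the data alone.

Choose slopes $\alpha_i^k\to\alpha_i$ with $\Phi_i(\sigma_i\alpha_i^k\nu)-\lambda_i^k=h$, where $h:=0$ if only one phase is present. Near the origin, $u_i^k$ vanishes for large $k$ on each compact subset of the interior of $\{U_i=0\}$. With two phases this holds because $u_j^k>0$ there, and with one phase it follows from Lemma \ref{l:nd}. Together with the uniform convergence, this shows that $u^k_{0,s}$ is $\overline\e$-flat for a fixed small $s$ and all large $k$.

Theorem \ref{t:flat} now shows that the free boundaries of $u^k$ are $C^{1,\gamma}$ graphs near $0$. Moreover, \eqref{e:exp} and the interior gradient estimate in (S2) show that $u^k$ is Lipschitz near $0$. This contradicts \eqref{e:norm}.
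\end{proof}

\subsection{A stability inequality}
\begin{lemma}\label{l:stab}
Let $B^1,\dots,B^m$ be disjoint balls given by Lemma \ref{l:sign} for points $x_\mu$ and radii $r_\mu$, all with the same $\delta$ and the same direction $e$. Let $\eta\in C_c^\infty(D)$ be equal to $1$ in a neighborhood of their closures. Then
\[
\sum_{\mu=1}^mr_\mu^{-2}E(B_{4r_\mu}(x_\mu))\le C(\delta)\int(1+|\nabla u|^2)|\nabla\eta|^2\,dx .
\]
\end{lemma}
\begin{proof}
Denote the last integral by $I$. All energies are computed in a fixed open set $A\Subset D$ containing the support of $\eta$.

\smallskip\noindent{\it Step 1. The cost of a translation.}
For small $|t|$, define $u^t$ by $u^t(x+t\eta(x)e)=u(x)$. A change of variables gives
\[
J(u^t)=\sum_i\int_{A\cap\Omega_i}\Big[\Phi_i\Big(\nabla u_i-\frac{t\,\pa_eu_i}{1+t\pa_e\eta}\nabla\eta\Big)+\lambda_i\Big](1+t\pa_e\eta)\,dx .
\]
The integrand is $C^{1,1}$ in $t$, with second derivative bounded by $C(1+|\nabla u|^2)|\nabla\eta|^2$. Hence $J(u^t)+J(u^{-t})-2J(u)\le Ct^2I$. Let $v:=\max\{u,u^t\}$, with $t>0$. We have
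\[
J(v)+J(\min\{u,u^t\})=J(u)+J(u^t).
\]
Both $u^{-t}$ and $\min\{u,u^t\}$ are competitors for $u$. We conclude that
\begin{equation}\label{e:cost}
J(v)\le J(u)+Ct^2I .
\end{equation}

\noindent{\it Step 2. The gain in one ball.}
Let $B=B_\rho(z)\subset\Omega_i$ be one of the balls, with parameters $r$ and $a$. For small $t$, in $B$ the function $v_i$ is the maximum (if $i=1$) or the minimum (if $i=2$) of $u_i$ and $u_i(\cdot-te)$. Thus $B_{\rho/2}(z)$ contains two balls of radius $\delta r/2$ such that $v_i=u_i$ on one and $|v_i-u_i|\ge\delta at$ on the other.

Let $f>0$ be the $\Phi_i$-harmonic function in $B$ with the boundary values of $v_i$. By comparison, $f-u_i$ has a constant sign. By the Harnack inequality, in $B_{\rho/2}(z)$ either $|f-u_i|\le\delta at/2$ everywhere or $|f-u_i|\ge c\delta at$ everywhere. In both cases, $|f-v_i|\ge c\delta at$ on one of the two small balls. By uniform convexity and the Poincar\'e inequality, replacing $v_i$ by $f$ in $B$ lowers $J$ by at least
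\[
c\int_B|\nabla(f-v_i)|^2\ge c\,r^{-2}\int_B|f-v_i|^2\ge c(\delta)\,t^2a^2r^{d-2}.
\]

\noindent{\it Step 3. Conclusion.}
We make this replacement in all the balls. The resulting function is a competitor for $u$, so by \eqref{e:cost} the total gain is at most $Ct^2I$. Since $a^2r^{d-2}=r^{-2}E(B_{4r})$, the lemma follows.
\end{proof}

\subsection{Proof of the dimension estimate}
\begin{proof}[Proof of Theorem \ref{t:min}]
Let $K\subset\Sing(u)$ be compact, and let $K_r$ be its open $r$-neighborhood. For large $l$, set $r_l:=2^{-l}$ and $S_l:=r_l^{-2}E(K_{r_l})$. Let $X_l$ be a maximal $r_l$-separated subset of $K$. We call $x\in X_l$ \emph{good} if $E(B_{2r_l}(x))\ge\vartheta E(B_{8r_l}(x))$.

The balls $B_{2r_l}(x)$, $x\in X_l$, cover $K_{r_l}$, and the balls $B_{8r_l}(x)$ have bounded overlap. We can therefore fix $\vartheta=\vartheta(d)$ so that
\begin{equation}\label{e:good}
S_l\le\sum_{x\in X_l\text{ good}}r_l^{-2}E(B_{8r_l}(x))+\tfrac12S_{l-3}.
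\end{equation}
For each good $x\in X_l$, Lemma \ref{l:sign} with $r=2r_l$ gives a ball contained in $B_{8r_l}(x)$. Its points have distance from $\Gamma$ between $2\delta r_l$ and $8r_l$. Consequently, each of these balls meets at most $C(\delta)$ of the others, counting all values of $l$. So the balls with $k\le l\le n$ split into $C(\delta)$ disjoint families, each with a single direction $e$.

We apply Lemma \ref{l:stab} to each family. We take $\eta=1$ on $K_{9r_k}$, supported in $K_{16r_k}$, with $|\nabla\eta|\le C/r_k$. Summing \eqref{e:good} over $l$, we get
\[
\sum_{l=k}^nS_l\le CS_{k-4}+\frac12\sum_{l=k-3}^nS_l,\qquad\text{hence}\qquad\sum_{l=k}^\infty S_l\le C\sum_{l=k-4}^{k-1}S_l .
\]
Thus $\Sigma_k:=\sum_{l\ge k}S_l$ is finite and satisfies $\Sigma_k\le\frac{C}{1+C}\Sigma_{k-4}$. It follows that $S_k\le C_{K,u}\,r_k^\tau$, for some $\tau>0$ depending only on the data. Therefore, for small $r$,
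\[
|K_r|\le E(K_r)\le C_{K,u}\,r^{2+\tau}.
\]
For $d\ge3$, this is the claimed bound on the Minkowski dimension. For $d=2$, a nonempty $K$ would satisfy $|K_r|\ge\pi r^2$, so $\Sing(u)=\emptyset$.
\end{proof}

\section{$C^{1,\gamma}$ regularity for the thin two-membrane problem}\label{s:lin}
In this section we prove Theorem \ref{t:lin}, in three steps:
\begin{itemize}
\item in Section \ref{ss:nd} we express the boundary conditions through pointwise normal derivatives;
\item in Section \ref{ss:cmp} we compare two solutions, and deduce continuity and a Lipschitz bound;
\item in Section \ref{ss:osc} we prove that the oscillation of the tangential derivatives decays.
\end{itemize}
Constants depend only on $d$ and the ellipticity. Let $\mathcal S$ be the class of functions satisfying $\M^-(D^2v)\le0\le\M^+(D^2v)$ in $\{y>0\}$, where we now enlarge the constants of $\M^\pm$ as needed. We use the following known results.
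\begin{itemize}
\item Nonnegative functions in $\mathcal S$ satisfy the Harnack inequality. Solutions of $G_i(D^2v)=0$ satisfy interior $C^{1,\alpha}$ estimates. Their derivatives, and the difference of two solutions, belong to $\mathcal S$. See \cite[Theorems 4.3, 5.3 and Corollary 5.7]{CC}.
\item Krylov's boundary estimate holds in the following pointwise form \cite{LZ}. Let $\gamma_0>0$ be small enough. If $v\in C(Q_{3/4})\cap\mathcal S$, $|v|\le1$ and $|v(z,0)|\le|z|^{1+\gamma_0}$, then
\begin{equation}\label{e:kry}
|v(z,y)-py|\le C(|z|+y)^{1+\gamma_0}\quad\text{in }Q_{1/2},\qquad\text{for some }|p|\le C .
\end{equation}
\end{itemize}
Fix $N\ge1$ with $\M^+(D^2(|z|^2-Ny^2))<0$, and set $\theta:=1/(2\sqrt N)$. Let $\mathcal C_r(z_0):=\{|z-z_0|\le r,\ 0\le y\le\theta r\}$, and let $\mathcal T_r(z_0)$ be its top face. We omit $z_0$ when it is $0$. We use two strict supersolutions:
\[
b_0(z,y):=|z|^2+Ny(2-y),\qquad b_1(z,y):=\tfrac12+|z|^2-Ny^2-N\theta y .
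\]
The first satisfies $b_0\ge|z|^2$ in $Q_1$, and $b_0\ge1$ on the top and the side of $Q_1$. The second satisfies, in $\mathcal C_1$,
\[
b_1\ge|z|^2,\qquad b_1(0,y)\le\tfrac12,\qquad\pa_yb_1<0 .
\]

\subsection{Pointwise normal derivatives}\label{ss:nd}
We call $z_0$ an \emph{upper point} of $v$ if a quadratic polynomial $P$ touches $v(\cdot,0)$ from above at $z_0$. Lower points are defined symmetrically. The next lemma is a variant of \cite[Lemma 11.17]{CS}.

\begin{lemma}\label{l:nor}
Let $v\in\mathcal S$ be bounded and upper semicontinuous in $Q_1$, and let $|z_0|<1$ be an upper point, with polynomial $P$. Then the limit
\[
\pa_yv(z_0):=\lim_{y\to0^+}\frac{v(z_0,y)-v(z_0,0)}y\in[-\infty,+\infty)
\]
exists. For every $p>\pa_yv(z_0)$ there is $K$ such that $v\le P(z)+K|z-z_0|^2+py$ near $(z_0,0)$.
\end{lemma}
\begin{proof}
After a translation and the subtraction of an affine function, we may assume that $z_0=0$, $v(0)=0$ and $v(z,0)\le C|z|^2$ near $0$. Let $\mathcal P$ be the set of $p$ such that $v\le K|z|^2+py$ near $0$ for some $K\ge0$. Comparison with a large multiple of $b_0(\cdot/r)$ shows that $\mathcal P\ne\emptyset$. Let $p^*:=\inf\mathcal P$. Clearly $\limsup_{y\to0}v(0,y)/y\le p^*$, so it suffices to prove that the lower limit is at least $p^*$.

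Otherwise $p^*>-\infty$, and $v(0,\theta r)\le(p^*-\delta)\theta r$ for some $\delta>0$ and a sequence $r\to0$. Take $p\in\mathcal P$, with constant $K$. The function $py+4Kr^2-v$ is nonnegative in $Q_{2r}$ and at least $\delta\theta r$ at $(0,\theta r)$. By the Harnack inequality,
\[
v\le py+4Kr^2-c\delta r\qquad\text{on }\mathcal T_r .
\]
For small $r$, it follows that
\[
v\le py+Kr^2b_0(\cdot/r)+c\delta r\big(b_1(\cdot/r)-\tfrac12\big)
\]
on $\pa\mathcal C_r$. Indeed, $b_1-\frac12$ is nonnegative on the bottom and the side, and at least $-\frac12$ on the top. By comparison, the inequality holds in $\mathcal C_r$. Hence $p^*\le p+2NKr-c\delta N\theta$. Letting $r\to0$ and then $p\to p^*$, we reach a contradiction.
\end{proof}

The symmetric statement holds at lower points of lower semicontinuous functions.

\begin{lemma}\label{l:pt}
Let $w$ be a relaxed solution and $|z_0|<1$.
\begin{itemize}
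\item[(P1)] If $z_0$ is an upper point of $\ow_i$, then $\pa_y\ow_i(z_0)\ge-\ell$.
\item[(P2)] If $z_0$ is a lower point of $\uw_i$ and $\pa_y\uw_i(z_0)>-\ell$, then $\ow_j(z_0,0)=-\uw_i(z_0,0)$. Moreover, $z_0$ is an upper point of $\ow_j$, and $\pa_y\uw_i(z_0)\le\pa_y\ow_j(z_0)$.
\end{itemize}
\end{lemma}
\begin{proof}
Property (P1) follows from (L1) and Lemma \ref{l:nor}. For (P2), let $P$ touch $\uw_i(\cdot,0)$ from below at $z_0$, and let $-\ell<p_i<\pa_y\uw_i(z_0)$. Set
\[
\phi_i:=P-K|z-z_0|^2+p_iy,\qquad\phi_j:=-P+K|z-z_0|^2+p_jy .
\]
For large $K$, the polynomial $\phi_i$ touches $\uw_i$ from below. By (L0), $\ow_j(\cdot,0)\le-P$ near $z_0$. If this inequality were strict at $z_0$, then $\ow_j\le\phi_j$ near $(z_0,0)$ for every $p_j$, contradicting (L2). So equality holds, and $z_0$ is an upper point of $\ow_j$. For $p_j>\pa_y\ow_j(z_0)$ and $K$ large, Lemma \ref{l:nor} and (L2) give $p_i\le p_j$.
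\end{proof}

\subsection{Comparison, continuity and Lipschitz estimates}\label{ss:cmp}
Given two relaxed solutions $w,w'$ of the same problem, we set
\[
\DD_1:=\ow_1-\uw_1',\qquad\DD_2:=\ow_2'-\uw_2,\qquad\DD[w,w']:=\max\{\DD_1,\DD_2\}.
\]

\begin{lemma}[Oscillation of the difference]\label{l:half}
Let $\DD=\DD[w,w']$, and suppose that both solutions are defined in a relative neighborhood of $\mathcal C_r(z_0)$. Then
\[
\DD(z_0,y)\le\frac12\sup_{\mathcal C_r(z_0)}\DD+\frac12\sup_{\mathcal T_r(z_0)}\DD\qquad\text{for }0\le y\le\theta r .
\]
\end{lemma}
\begin{proof}
Call the two suprema $M$ and $m$; we may assume that $M>m$. The polynomial
\[
\phi:=m+(M-m)\,b_1\Big(\frac{z-z_0}r,\frac yr\Big)
\]
satisfies $\DD\le\phi$ on the top and the side of the cylinder, and $\phi(z_0,y)\le(M+m)/2$. It suffices to prove that $\DD\le\phi$ in $\mathcal C_r(z_0)$. Suppose that this fails.

\smallskip\noindent{\it Step 1. Reduction to upper and lower points.}
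For $\xi$ in a small closed ball of $\R^{d-1}$, let $w^\xi(z,y):=w(z+\xi,y)$. We maximize
\[
\DD[w^\xi,w'](x)-\phi(x)-|\xi|^2/\eta
\]
over such $\xi$ and over $x\in\mathcal C_r(z_0)$. The maximum is bounded below by a positive constant. As $\eta\to0$, the maximizing $\xi$ tends to $0$. By upper semicontinuity, for small $\eta$ the maximizing $x$ is not on the top or the side. It is not interior either, since $\DD_1,\DD_2\in\mathcal S$ and $\M^+(D^2\phi)<0$. Hence $x=(\hat z,0)$ with $|\hat z-z_0|<r$. We rename $w^\xi$ as $w$.

Suppose that $\DD_1$ attains the maximum. Varying $\xi$ with $z$ fixed, we see that $\hat z$ is an upper point of $\ow_1$. Varying $z$ with $z+\xi$ fixed, we see that it is a lower point of $\uw_1'$. Varying $y$ and using $\pa_y\phi<0$, we can compare the normal derivatives. The same applies to $\DD_2$. Thus, at $\hat z$,
\begin{equation}\label{e:two}
\pa_y\ow_1<\pa_y\uw_1'\ \text{ if $\DD_1$ attains the maximum},\qquad
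\pa_y\ow_2'<\pa_y\uw_2\ \text{ if $\DD_2$ does}.
\end{equation}

\noindent{\it Step 2. Both membranes attain the maximum.}
The argument is symmetric under exchanging both the indices and the two solutions, so we may assume that $\DD_1$ attains the maximum. By (P1) and \eqref{e:two}, $\pa_y\uw_1'>-\ell$. By (P2) for $w'$, we have $\ow_2'=-\uw_1'$ at $(\hat z,0)$ and $\pa_y\uw_1'\le\pa_y\ow_2'$. By (L0) for $w$, at this point
\[
\DD_2=-\uw_1'-\uw_2\ge-\uw_1'+\ow_1=\DD_1 .
\]
So $\DD_2$ attains the maximum too, and $\pa_y\uw_2>\pa_y\ow_2'>-\ell$. Applying (P2) to $w$, we obtain
\[
\pa_y\ow_1<\pa_y\uw_1'\le\pa_y\ow_2'<\pa_y\uw_2\le\pa_y\ow_1,
\]
which is a contradiction.
\end{proof}

\begin{lemma}[Continuity and tangential Lipschitz estimate]\label{l:lip}
Let $w$ be a relaxed solution with $|w_i|\le1$. Then $\ow_i=\uw_i$ on $\{y=0,\ |z|<1\}$, and $|\nabla_zw_i|\le C$ in $Q_{1/2}\cap\{y>0\}$.
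\end{lemma}
\begin{proof}
The function $\DD[w,w]=\max_i(\ow_i-\uw_i)$ is nonnegative and vanishes for $y>0$. Let $M(\rho)$ be its supremum over $Q_\rho$. Lemma \ref{l:half} gives $M(\rho)\le\frac12M(\rho+r)$ for every small $r>0$. Iterating, we get $M(\rho)=0$ for $\rho<1$.

Next, for $|\xi|\le1/8$, consider
\begin{equation}\label{e:dq}
\DD[w^\xi,w]=\max_i\sigma_i\big(w_i(z+\xi,y)-w_i(z,y)\big).
\end{equation}
Let $M(\rho)$ now denote the supremum of its positive part over $Q_\rho$. By the interior gradient estimate, \eqref{e:dq} is at most $C|\xi|/y$ in $Q_{3/4}$. We use this bound where $y\ge\theta r$, and Lemma \ref{l:half} elsewhere. This gives
\[
M(\rho)\le\tfrac12M(\rho+r)+C|\xi|/r\qquad\text{for }\tfrac12\le\rho<\rho+r\le\tfrac34 .
\]
We iterate with $r_n=\frac1{12}(2/3)^n$, $n\ge0$. Since $\sum r_n=1/4$ and $\sum2^{-n}/r_n<\infty$, we obtain $M(1/2)\le C|\xi|$. The estimate follows by using both $\xi$ and $-\xi$.
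\end{proof}

\subsection{$C^{1,\gamma}$ estimates}\label{ss:osc}
For $e\in\{\pm e_1,\dots,\pm e_{d-1}\}$ and $r\le1/2$, define
\[
M_e(r):=\sup_{Q_r\cap\{y>0\}}\max_i\sigma_i\pa_ew_i,\qquad\mu_e(r):=M_e(r)+M_{-e}(r),\qquad\mu(r):=\max_e\mu_e(r).
\]
Thus both $\pa_ew_1$ and $-\pa_ew_2$ take values in the interval $[-M_{-e}(r),M_e(r)]$, which has length $\mu_e(r)$.

\begin{lemma}[Decay at contact points]\label{l:osc}
There are $c,s\in(0,1)$ such that, if $w_1(0)+w_2(0)=0$, then $\mu(sr)\le(1-c)\mu(r)$ for all $r\le1/2$.
\end{lemma}
\begin{proof}
The class of problems is invariant under dilations and under multiplication by positive constants, which only change $G_i$ and $\ell$. It is also invariant under subtracting $\sigma_ia\cdot z$ from $w_i$. We may therefore assume that $r=1$, $\mu(1)=1$ and $|\pa_ew_i|\le1$ for all coordinate directions $e$. It suffices to prove that $\mu_e(s)\le\mu_e(1)-c$ whenever $\mu_e(1)\ge1/2$. Fix such an $e$. Write $M_{\pm e}$ for $M_{\pm e}(1)$, and let $m$ be the midpoint of $[-M_{-e},M_e]$.

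\smallskip\noindent{\it Step 1. From the boundary to the interior.}
Define
\[
q_i(z):=4\sigma_i\big(w_i(z+e/4,0)-w_i(z,0)\big),\qquad\mathcal T:=\{|z|\le3/4,\ y=\theta/2\}.
\]
We claim that there is $c_1>0$ such that, for $z_0\in\{0,-e/4\}$:
\begin{itemize}
\item if $q_i(z_0)\le m$, then $\sigma_i\pa_ew_i\le M_e-c_1$ on $\mathcal T$;
\item if $q_i(z_0)\ge m$, then $\sigma_i\pa_ew_i\ge-M_{-e}+c_1$ on $\mathcal T$.
\end{itemize}
We call the membrane $i$ \emph{low} if the first conclusion holds, and \emph{high} if the second does.

The two claims are symmetric, and we prove the first. The function
\[
f(z,y):=M_e-4\sigma_i\big(w_i(z+e/4,y)-w_i(z,y)\big)
\]
is nonnegative in $Q_{3/4}$, belongs to $\mathcal S$, and is $8\sqrt d$-Lipschitz in $z$. Since $f(z_0,0)\ge1/4$, we have $f(z,0)\ge1/8$ for $|z-z_0|\le\rho:=1/(64\sqrt d)$. Comparison with $\frac18\big(1-b_0((z-z_0)/\rho,y/\rho)\big)$ gives $f(z_0,y_1)\ge1/16$, where $y_1:=\rho/(4N)$. By the mean value theorem, $M_e-\sigma_i\pa_ew_i\ge1/16$ at some point with $|z|\le1/4$ and $y=y_1$. This function is nonnegative and belongs to $\mathcal S$, so the Harnack inequality proves the claim.

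\smallskip\noindent{\it Step 2. The membranes are both low or both high.}
On $\{y=0\}$, the sum $w_1+w_2$ has a maximum at the origin. Therefore
\[
q_1(0)\le q_2(0),\qquad q_1(-e/4)\ge q_2(-e/4).
\]
By Step 1, each membrane is low or high. If the assertion fails, then one membrane is not low and the other is not high. If the first is not low and the second is not high, then $q_1(0)>m>q_2(0)$. In the opposite case, $q_1(-e/4)<m<q_2(-e/4)$. Both are impossible.

\smallskip\noindent{\it Step 3. From the interior back to the boundary.}
Replacing $e$ by $-e$ if necessary, we may assume that both membranes are low. Let $|z_0|\le1/8$ and $0<t\le1/8$. By \eqref{e:dq}, the function $\DD[w^{te},w]$ is at most $tM_e$ in $\mathcal C_{1/2}(z_0)$, and at most $t(M_e-c_1)$ on $\mathcal T_{1/2}(z_0)$. Lemma \ref{l:half} gives
\[
\DD[w^{te},w](z_0,y)\le t(M_e-c_1/2)\qquad\text{for }0\le y\le\theta/2 .
\]
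We divide by $t$ and let $t\to0$. This yields $M_e(s)\le M_e-c_1/2$, with $s:=\min\{1/8,\theta/2\}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:lin}]
Part (i) is contained in Lemma \ref{l:lip}. For (ii), note that the lower points of the continuous function $w_1$ are dense in $\{|z|<1\}$. When $\ell=+\infty$, (P2) gives $w_1+w_2=0$ at each of them, and hence everywhere.

We prove (iii). By Lemmas \ref{l:lip} and \ref{l:osc}, $\mu(r)\le Cr^{\gamma_0}$ for some $\gamma_0>0$, which we take small enough for \eqref{e:kry}. The nested intervals $[-M_{-e}(r),M_e(r)]$ shrink to the components of a vector $a$, with $|a|\le C$. Hence
\[
|w_i(z,0)-w_i(0)-\sigma_ia\cdot z|\le C|z|^{1+\gamma_0}.
\]
By \eqref{e:kry}, there are $p_1,p_2$, with $|p_i|\le C$, such that
\[
|w_i-w_i(0)-\sigma_ia\cdot z-p_iy|\le C(|z|+y)^{1+\gamma_0}\qquad\text{in }Q_{1/2}.
\]
It remains to show that $p_1=p_2\ge-\ell$. We use the following consequence of Lemma \ref{l:half}, obtained by letting $r\to0$. A function $\DD$ as in that lemma, with $\DD(0)=0$, cannot satisfy
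\begin{equation}\label{e:last}
\DD\le-cy+o(|z|+y)\qquad\text{with }c>0 .
\end{equation}
Suppose that $p_1<-\ell$. For $K$ large, the pair
\[
w':=\big(w_1(0)+a\cdot z-\ell y,\ -K-a\cdot z-\ell y\big)
\]
is a relaxed solution. Near the origin $\DD[w,w']=w_1-w_1'$, and this function satisfies \eqref{e:last}. So $p_1\ge-\ell$, and by symmetry $p_2\ge-\ell$.

Finally, suppose that $p_1>q>p_2$ for some $q$. Then $q>-\ell$, so $w_i':=w_i(0)+\sigma_ia\cdot z+qy$ defines a relaxed solution. The function
\[
\DD[w',w]=\max\{(q-p_1)y,\,(p_2-q)y\}+o(|z|+y)
\]
satisfies \eqref{e:last}, a contradiction. So $p_1\le p_2$, and by symmetry $p_1=p_2$.
\end{proof}

\end{document}
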